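# The Q-system cluster algebra is the K-theory of the affine Grassmannian, in every type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Cautis–Williams conjecture for all Dynkin types: the coherent Satake category is a monoidal categorification of the quantum cluster algebra of the Q-system. The result holds integrally, and this cluster algebra equals its upper cluster algebra. As a consequence, every untwisted Q-system is integrable, both classically and after quantization, and we determine all rational conserved quantities of the classical system.

## 1. Introduction

Let $\mathfrak g$ be a simple Lie algebra with Cartan matrix $C_{ab}=\langle\alpha_a^\vee,\alpha_b\rangle$, $a,b\in I$, and highest root $\theta$. Put $t_a=|\theta|^2/|\alpha_a|^2$. The Q-system is the recursion

$$Q_{a,m+1}Q_{a,m-1}=Q_{a,m}^2+\prod_{c\sim a}\ \prod_{i=0}^{|C_{ac}|-1}Q_{c,\lfloor (t_cm+i)/t_a\rfloor}.\tag{1}$$

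Its time evolution is $Q_{a,m}\mapsto Q_{a,m+t_a}$. Di Francesco and Kedem [DK1] realized it by mutations of the cluster $(Q_{a,0};Q_{a,1})$ with exchange matrix

$$B=\begin{pmatrix}C-C^T&C^T\\-C&0\end{pmatrix}.$$

We identify this cluster algebra and use the identification to find the conserved quantities.

### Previous results

*Integrability.* Type $A$ is treated in [DK2]. Williams [Wi] proved classical integrability in the simply-laced and twisted types. Vichitkunakorn [V] built conserved quantities from dimers in types $A$ and $B$, conjectured that those of type $B$ Poisson commute, and asked about the other types. Di Francesco and Kedem [DK3] proved quantum integrability in all non-exceptional types.

*The algebra.* Cautis and Williams [CW, Conjecture 1.10] conjectured that this cluster algebra is categorified by the equivariant perverse coherent sheaves on the affine Grassmannian. They proved this for $GL_n$. Dumanski [Du] constructed the exact sequences corresponding to (1) in simply-laced types. Kato [Ka] embedded the K-theory ring in a quantum torus in all types. Cluster structures for gauge groups built from general linear groups are studied in [SS, Li]. To my knowledge, the conjecture was open outside type $A$.

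### New results

Let $G$ be a connected complex reductive group with simply connected derived group and connected centre. Every Dynkin type occurs, and $GL_n$ is an example. Let $\mathcal P$ be the category of $G[[t]]\rtimes\mathbb G_m$-equivariant perverse coherent sheaves on $\mathrm{Gr}_G$, and let $K=K^{G[[t]]\rtimes\mathbb G_m}(\mathrm{Gr}_G)$ be its Grothendieck ring.

In §2.1 we define a quantum seed with principal part $B$ and invertible frozen variables. Let $\mathcal A\subset\mathcal U$ be its quantum cluster algebra and upper quantum cluster algebra over $\mathbb Z[q^{\pm1/2}]$.

**Theorem A.** *We have $K\cong\mathcal U=\mathcal A$. Under this isomorphism:*

1. *Every quantum cluster monomial is the class of a real simple object, and every exchange relation comes from a short exact sequence.*
2. *For all $a$ and $m$, the variable $Q_{a,m}$ is the class of $\mathrm{IC}(\omega_a^\vee,m\omega_a)$, up to a frozen monomial.*

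Section 8 deduces the form without frozen variables, for the simply connected group acting on the adjoint Grassmannian.

**Theorem B.** *For every simple $\mathfrak g$, the fundamental representations give algebraically independent Laurent polynomials $H_a$ $(a\in I)$ in the initial data of (1), with nonnegative coefficients, such that:*

1. *The $H_a$ are conserved and commute for the log-canonical Poisson bracket with matrix $(B^T)^{-1}$. They lift to commuting conserved quantities of the quantum Q-system.*
2. *Every rational conserved quantity of (1) is a rational function of the $H_a$.*

Part 1 appears to be new classically for $F_4$ and $G_2$, and in the quantum case for all five exceptional types. By part 2, any two conserved quantities Poisson commute. In particular, Conjecture 6.6 of [V] holds.

The proof is uniform in the type. It uses the $r$-matrices of [KKKO1, KKKO2, CW]. Lemma 2 follows an idea of [KK], the use of two extreme monomials in §5 follows [Qi], and the use of freezing in §7 follows [Mu]. The main new steps are a reduction to rank one (§4) and a generation argument using affine Demazure operators (§7).

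## 2. Conventions and quoted results

Put $q=v^2$ and $\Bbbk=\mathbb Z[v^{\pm1}]$. We write $u\doteq u'$ for equality up to a power of $v$. Two elements *quasi-commute* if $uu'\doteq u'u$.

### 2.1. The seed

Let $P$ and $P^\vee$ be the character and cocharacter lattices of a maximal torus $T$, and let $W$ be the Weyl group. For $\lambda\in P^\vee$ and $\mu\in P$, write $\lambda_a=\langle\lambda,\alpha_a\rangle$ and $\mu_a=\langle\alpha_a^\vee,\mu\rangle$. Let $P_0^\vee$ and $P_0$ be the sublattices where all these coordinates vanish.

The hypotheses on $G$ say that we can choose fundamental weights $\omega_a\in P$ and fundamental coweights $\omega_a^\vee\in P^\vee$. They pass to Levi subgroups. Fix $\rho\in P$ with all $\rho_a=1$, and put $d(\lambda)=\sum_{\alpha>0}\langle\lambda,\alpha\rangle$.

Let $\mathcal T$ be the quantum torus with $\Bbbk$-basis $y^\mu z^\lambda$ and relations $z^\lambda y^\mu=q^{\langle\lambda,\mu\rangle}y^\mu z^\lambda$. Give $y^\mu z^\lambda$ *degree* $d(\lambda)$. For $\Gamma=P^\vee\oplus P$, set

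$$\{(\lambda,\mu),(\lambda',\mu')\}=\langle\lambda,\mu'\rangle-\langle\lambda',\mu\rangle,\qquad E^{\lambda,\mu}=v^{\langle\lambda,\mu+\rho\rangle}y^\mu z^\lambda .$$

Then $E^\gamma E^{\gamma'}=v^{\{\gamma,\gamma'\}}E^{\gamma+\gamma'}$.

The mutable basis vectors of our seed, and the corresponding columns of its exchange matrix, are

$$e_a=(\omega_a^\vee,0),\quad f_a=(\omega_a^\vee,\omega_a),\qquad b_{e_a}=-(\alpha_a^\vee,\alpha_a),\quad b_{f_a}=(\alpha_a^\vee,0).$$

The frozen vectors are any basis of $\Gamma_0=P_0^\vee\oplus P_0$. A *frozen monomial* is an element $v^nE^\gamma$ with $\gamma\in\Gamma_0$. Expanding the columns modulo $\Gamma_0$ gives exactly $B$.

Writing $\varepsilon_j$ for the basis vectors, including the frozen ones, we have

$$\{b_k,\varepsilon_j\}=\delta_{kj}.\tag{2}$$

So this is a quantum seed. We use the following facts from [BZ, §§3–7].

* Relation (2) persists under mutation. The mutated variable is $E^{-\varepsilon_k+[b_k]_+}+E^{-\varepsilon_k+[-b_k]_+}$.
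* $\mathcal U$ is the intersection of $\mathcal T$ with the tori of the adjacent seeds.
* For an acyclic seed, the upper cluster algebra is generated by the frozen monomials, the cluster variables of the seed, and their one-step mutations.
* The bar anti-involution inverts $v$, fixes all quantum cluster monomials, and preserves $\mathcal U$.

### 2.2. Sheaves and leading terms

Loop rotation acts through its double cover, and $t$ has weight $q$. For $\nu\in P^\vee$, let $S_\nu$ be the closure of the Iwahori orbit of $t^\nu$. The following facts are standard [Ku, Zh, CW].

The varieties $S_\nu$ are normal and Cohen–Macaulay, have rational singularities, and satisfy $R\Gamma(\mathcal O)=\mathbb C$. For dominant $\lambda$, $S_\lambda$ is the closure of the $G[[t]]$-orbit $\mathrm{Gr}^\lambda$. It is Gorenstein of dimension $d(\lambda)$, and its boundary has codimension at least two. If $w$ is minimal in $wW_\lambda$, where $W_\lambda$ is the stabilizer, then $S_{w\lambda}$ has codimension $\ell(w)$ in $S_\lambda$.

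The convolution map $\pi:S_\lambda\tilde\times S_{\lambda'}\to S_{\lambda+\lambda'}$ is an isomorphism over $\mathrm{Gr}^{\lambda+\lambda'}$. It is crepant, because the canonical bundles are restrictions of the critical line bundle, which is multiplicative under convolution.

The category $\mathcal P$ is rigid and of finite length, and convolution is exact [AB, BFM, CW]. Its simple objects are the $\mathrm{IC}(\lambda,V)$, with $\lambda$ dominant and $V$ an irreducible representation of $Z_G(\lambda)\times\mathbb G_m$. On $\mathrm{Gr}^\lambda$, this object is the bundle with fibre $V$ at $t^\lambda$, shifted by $[\langle\lambda,\rho\rangle]$. This differs from the usual shift $[d(\lambda)/2]$ by an additive function of the connected component, so it gives an equivalent monoidal category.

The support and cosupport conditions defining IC sheaves imply:

> **(CM)** An equivariant maximal Cohen–Macaulay (MCM) sheaf of rank one on $S_\lambda$ is, after this shift, a simple object of $\mathcal P$.

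Filter $K$ by dimension of support. For $0\ne u\in K$, define

$$\operatorname{lt}(u)=\sum_\lambda f_\lambda(y)z^\lambda\in\mathcal T.$$

The sum is over the orbits of top dimension, and $f_\lambda$ is $(-1)^{\langle\lambda,\rho\rangle}$ times the character of the fibre of $u|_{\mathrm{Gr}^\lambda}$ at $t^\lambda$. Since $\pi$ is an isomorphism over the open orbit, $\operatorname{lt}$ is multiplicative, and

$$\operatorname{gr}K=\bigoplus_{\lambda\text{ dominant}}\Bbbk[P]^{W_\lambda}z^\lambda.\tag{3}$$

A simple object is determined by its leading term.

### 2.3. Localization

Let $R_T=\Bbbk[P]$, with monomials now written $x^\mu$, and let $R=R_T^W$. We regard $R$ as the subring of $K$ supported at the base point. Let $\mathcal D=\bigoplus_\lambda\operatorname{Frac}(R_T)\,t^\lambda$, with $t^\lambda x^\mu=q^{\langle\lambda,\mu\rangle}x^\mu t^\lambda$. This is a Noetherian domain on which $W$ acts.

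Localization embeds $\mathcal M=K^{T\times\mathbb G_m}(\mathrm{Gr})$ in $\mathcal D$, sending the skyscraper at $t^\lambda$ to $t^\lambda$. It embeds $K$ as a subring of $\mathcal D^W$, and $\mathcal M=R_TK$. The classes $O_\nu=[\mathcal O_{S_\nu}]$ form an $R_T$-basis of $\mathcal M$. The denominators of their coefficients are products of factors $1-q^jx^\alpha$, with $\alpha$ a root. See [CG, LSS, Ka].

Suppose $I$ is connected. Put $x^{\alpha_0}=qx^{-\theta}$ and $s_0(m)=t^{-\theta^\vee}s_\theta(m)$ for $m\in\mathcal D$. The Demazure operators

$$D_i=(1-x^{\alpha_i})^{-1}(1-x^{\alpha_i}s_i),\qquad i\in I\cup\{0\},$$

preserve $\mathcal M$ and commute with right multiplication by $K$. They have these further properties:

* $D_iO_\nu$ is either $O_\nu$ or a Schubert class of larger dimension.
* For $\nu$ in the coroot lattice, $O_\nu=D_{i_1}\cdots D_{i_n}(1)$ for some word.
* $D=D_{w_0}$ maps $\mathcal M$ to $K$ and fixes $K$ pointwise.

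### 2.4. Renormalized r-matrices

A simple object $M$ is *real* if $M*M$ is simple. By [CW, §§4–5], following [KKKO1] and [KKKO2, §§3–4], any nonzero $M,N\in\mathcal P$ have a nonzero map $r_{M,N}:M*N\to N*M$ of some degree $\Lambda(M,N)$. The number $\mathfrak d(M,N)=\Lambda(M,N)+\Lambda(N,M)$ is nonnegative, and the following hold.

**(R1)** If $L$ is a composition factor of $N*N'$, then $\Lambda(M,L)\le\Lambda(M,N)+\Lambda(M,N')$. The same holds in the other argument.

In (R2) and (R3), $M$ is real simple and $N$ is simple.

**(R2)** The following are equivalent: $\mathfrak d(M,N)=0$; $M*N$ is simple; $N*M$ is simple; $[M]$ and $[N]$ quasi-commute. We then say that $M$ and $N$ *commute*. In this case $\Lambda(M,N)$ is a fixed nonzero multiple of the quasi-commutation exponent.

**(R3)** $M*N$ has a simple head and a simple socle. Each has multiplicity one and, given $M$, determines $N$. A composition factor $L$ satisfies $\Lambda(M,L)\le\Lambda(M,N)$, with equality exactly for the head. It also satisfies $\Lambda(L,M)\le\Lambda(N,M)$, with equality exactly for the socle.

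We recall the reason for the equality cases. The map $r_{M,M}$ is scalar, so $r_{M,M*N}$ is a multiple of $M*r_{M,N}$. It kills $M*\ker r_{M,N}$, which gives strict inequality below the head. It is nonzero on the head. Otherwise rigidity would give a subobject $N'\subset N$ with $\operatorname{im}r_{M,N}\subset N'*M$ and $M*N'\subset\ker r_{M,N}$, which is impossible for simple $N$. The socle is treated symmetrically.

By (R1) and (R2), a product of pairwise commuting real simple objects is real simple.

## 3. The initial cluster

**Lemma 1.** *Let $\lambda,\lambda'$ be dominant and let $w$ be minimal in $wW_\lambda$. Then $\pi$ maps $S_{w\lambda}\tilde\times S_{\lambda'}$ birationally onto $S_{w(\lambda+\lambda')}$. Hence $O_{w\lambda}O_{\lambda'}=O_{w(\lambda+\lambda')}$.*

*Proof.* This factorization is well known. The image is closed, irreducible and Iwahori-stable. It contains $t^{w(\lambda+\lambda')}$ and has dimension at most $d(\lambda+\lambda')-\ell(w)$. So it equals $S_{w(\lambda+\lambda')}$. The map is birational because $\pi$ is an isomorphism over the open orbit. Both varieties have rational singularities, so $R\pi_*\mathcal O=\mathcal O$. ∎

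**Lemma 2.** *Let $M_1,\dots,M_n$ be commuting real simple objects with product $M$, and let $N$ be simple. For $k\gg0$, every composition factor of $M^{*k}*N$ commutes with every $M_i$.*

*Proof.* Let $L$ be a composition factor of $M_i*N$. By (R1), $\mathfrak d(M_j,L)\le\mathfrak d(M_j,N)$ for all $j$. If $\mathfrak d(M_i,N)>0$, then $M_i*N$ is not simple, so its head and socle are different composition factors. Then (R3) gives $\mathfrak d(M_i,L)<\mathfrak d(M_i,N)$. Iterate. ∎

From now on put $Q_{a,m}=[\mathrm{IC}(\omega_a^\vee,m\omega_a)]\in K$, and

$$X_a=Q_{a,0},\qquad Y_a=Q_{a,1},\qquad Z_a=Q_{a,-1}.$$

We call a class simple or real when its object is. The *frozen objects* $\mathrm{IC}(\lambda,\mu)$, $(\lambda,\mu)\in\Gamma_0$, are invertible. They therefore commute with every simple object.

**Lemma 3.** *The classes $X_a,Y_a,Z_a$ are real and commute with every $X_b$. For $b\ne a$, both $Y_a$ and $Z_a$ commute with $Y_b$.*

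*Proof.* Write $\varpi=\omega_a^\vee$. Let $F_0=\mathcal O_{S_\varpi}$, let $F_{-1}$ be the ideal sheaf of the divisor $S_{s_a\varpi}$, and let $F_1$ be its dual. The divisor is Cohen–Macaulay and $S_\varpi$ is Gorenstein, so all three sheaves are MCM. On $\mathrm{Gr}^\varpi$, $F_m$ is the line bundle of weight $m\omega_a$. It is equivariant, being the reflexive extension of that bundle. By (CM), its shift represents $Q_{a,m}$.

By Lemma 1, $F_0*\mathcal O_{S_\lambda}=\mathcal O_{S_{\varpi+\lambda}}$, and $F_{-1}*\mathcal O_{S_\lambda}$ is the ideal sheaf of $S_{s_a(\varpi+\lambda)}$ in $S_{\varpi+\lambda}$. Both are MCM. Since $\pi$ is crepant, Grothendieck duality identifies $F_1*\mathcal O_{S_\lambda}$ with the dual of this ideal sheaf, which is also MCM. So all these products are simple. In particular $X_b$ is real, and (R2) gives commutation with $X_b$.

Next, $F_m\tilde\boxtimes F_m$ is an MCM sheaf $\mathcal O(\Delta)$ on $S_\varpi\tilde\times S_\varpi$. Modulo $P_0$, the weight of the canonical bundle of $\mathrm{Gr}^\varpi$ is a nonzero multiple of $\omega_a$. Hence $\Delta$ is $\mathbb Q$-linearly equivalent to a rational multiple of the canonical divisor. It is therefore $\mathbb Q$-Cartier and $\pi$-numerically trivial.

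Gorenstein rational singularities are canonical. Relative Kawamata–Viehweg vanishing [KMM, 1-2-5 and 1-2-6] thus gives $R^i\pi_*\mathcal O(\pm\Delta)=0$ for $i>0$. By duality, the derived dual of the sheaf $\pi_*\mathcal O(\Delta)$ is the sheaf $\pi_*\mathcal O(-\Delta)$. So $F_m*F_m$ is MCM, and $Q_{a,m}$ is real for $m=0,\pm1$.

Finally, let $b\neq a$. Choose $n$ so that the leading terms cancel in

$$u=Q_{a,\pm1}Y_b-v^nY_bQ_{a,\pm1}.$$

This element quasi-commutes with every $X_c$ and every frozen class, with the same exponents as $Q_{a,\pm1}Y_b$. If $u\neq0$, every term of $\operatorname{lt}(u)$ is therefore a multiple of $y^{\pm\omega_a+\omega_b}z^\lambda$ for some $\lambda$. By (3), $\lambda$ is dominant and $\lambda_a,\lambda_b\ge1$. Hence $d(\lambda)\ge d(\omega_a^\vee+\omega_b^\vee)$, contradicting the cancellation. So $u=0$. ∎

Thus the $X_a$, the $Y_a$ and the frozen classes quasi-commute, and their leading exponents give our basis of $\Gamma$. They generate a copy of $\mathcal T$ in the skew field of fractions of $\mathcal D$. We identify this copy with $\mathcal T$ by sending each generator to its leading term:

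$$X_a=z^{\omega_a^\vee},\qquad Y_a=y^{\omega_a}z^{\omega_a^\vee}.$$

By Lemma 1, $z^\lambda=(-1)^{\langle\lambda,\rho\rangle}O_\lambda$ for dominant $\lambda$.

**Proposition 4.** *We have $K\subset\mathcal T$, and $\operatorname{lt}(u)$ is the top-degree part of $u$.*

*Proof.* Let $L$ be a simple object commuting with all $X_a$ and $Y_a$. The form on $\Gamma$ is nondegenerate, so $\operatorname{lt}[L]$ is a monomial $m$. Choose a monomial $m'$ such that $m'$ and $m'm$ have nonnegative exponents in the $X_a,Y_a$.

The element $m'[L]-m'm\in K$ has the same quasi-commutation exponents as $m'm$. If it were nonzero, its leading term would be a multiple of $m'm$. But it has smaller degree. So $[L]=m$.

Now let $u\in K$. By Lemma 2, there is a monomial $m'$ such that $m'u$ is a polynomial in the initial cluster. Hence $u\in\mathcal T$. The second assertion follows from multiplicativity of $\operatorname{lt}$. ∎

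## 4. The equality $K=\mathcal U$

Fix $a\in I$, and write $\omega,\varpi,\alpha,\alpha^\vee$ for $\omega_a,\omega_a^\vee,\alpha_a,\alpha_a^\vee$.

**Lemma 5.** $Z_a=y^{-\omega}z^{\varpi}(1+z^{-\alpha^\vee})$.

*Proof.* The class $Z_a$ quasi-commutes with every $X_b$, with $Y_b$ for $b\ne a$, and with the frozen classes. Hence

$$Z_a=y^{-\omega}\sum_{k\ge0}c_kz^{\varpi-k\alpha^\vee},\qquad c_k\in\Bbbk,\quad c_0=1.$$

Then $Y_aZ_a\doteq\sum_k c_kz^{2\varpi-k\alpha^\vee}$ lies in $K$. An element of $K$ involving only $z$ has only dominant exponents, as one sees by repeatedly subtracting its leading term. So $c_k=0$ for $k\ge2$.

We have $R\Gamma(F_{-1})=0$. Pushing forward to the first factor of the convolution variety gives $R\Gamma(F_1*F_{-1})=0$. For dominant $\lambda$, the equivariant Euler characteristic of $z^\lambda$ is $(-1)^{\langle\lambda,\rho\rangle}$. Therefore $1-c_1=0$. ∎

Let $\Gamma_a=\{(\lambda,\mu):\lambda_a=\mu_a=0\}$, and let

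$$K_a=K[X_b^{-1},Y_b^{-1}:b\ne a]\subset\mathcal T.$$

By Lemma 2 and (R1), $K_a$ is spanned by the elements $E^\gamma[L]$, where $\gamma\in\Gamma_a$ and $L$ is simple and commutes with $X_b,Y_b$ for all $b\ne a$. Each such element is supported in one coset of $\Gamma_a^\perp=\mathbb Z\alpha^\vee\oplus\mathbb Z\alpha$. So $K_a$ is graded by these cosets.

Every $u\in K_a$ can be moved into $K$ by some $E^\gamma$ with $\gamma\in\Gamma_a$. Hence (3) gives:

> **(∗)** For $u\in K_a$, each term $f(y)z^\lambda$ of $\operatorname{lt}(u)$ has $\lambda_a\ge0$. If $\lambda_a=0$, then $f$ is $s_a$-invariant.

Let $\mathcal U_a$ be the upper cluster algebra of our seed with only $X_a$ and $Y_a$ mutable.

**Lemma 6.** $K_a=\mathcal U_a$.

*Proof.* Take the class in $R\subset K$ of the irreducible representation with highest weight $\omega$. Let $h\in K_a$ be its homogeneous component in the coset of $(0,\omega)$. Then $\operatorname{lt}(h)=y^\omega+y^{\omega-\alpha}$.

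The element $hX_a-Y_a-y^{2\omega-\alpha}Z_a\in K_a$ involves only the powers $z^{\varpi-k\alpha^\vee}$ with $k\ge1$. By (∗) it is zero. Thus

$$hX_a=Y_a+y^{2\omega-\alpha}Z_a,\qquad h=y^\omega+y^{\omega-\alpha}(1+z^{-\alpha^\vee}).\tag{4}$$

Consequently $K_a$ contains

$$X_a':=hY_a-y^{2\omega-\alpha}X_a=y^{2\omega}z^\varpi+q^{-1}y^{2\omega-\alpha}z^{\varpi-\alpha^\vee}.\tag{5}$$

In normalized monomials,

$$Z_a\doteq E^{\varpi,-\omega}+E^{\varpi-\alpha^\vee,-\omega},\qquad X_a'\doteq E^{\varpi,2\omega}+E^{\varpi-\alpha^\vee,2\omega-\alpha}.$$

Up to monomials with exponents in $\Gamma_a$, these are the mutations of $Y_a$ and $X_a$. A seed with two mutable vertices is acyclic, so $\mathcal U_a\subset K_a$.

Conversely, (4) shows that $h$ is Laurent in the cluster containing $X_a,Z_a$, and (5) shows that it is Laurent in the cluster containing $X_a',Y_a$. So $h\in\mathcal U_a$.

The ring $\Bbbk[P]^{s_a}$ is generated by $\operatorname{lt}(h)$ and the $y^\mu$ with $\mu_a=0$. Over this ring, $\Bbbk[P]$ has basis $1,y^\omega$. So every homogeneous leading term allowed by (∗) is that of a homogeneous expression in $h$, $X_a$, $Y_a$ and the $E^\gamma$ with $\gamma\in\Gamma_a$. Subtracting this expression from a homogeneous element of $K_a$ lowers $\lambda_a$. By (∗) the process ends, so $K_a\subset\mathcal U_a$. ∎

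**Proposition 7.** $K=\mathcal U$.

*Proof.* By §2.1 and Lemma 6, $\mathcal U=\bigcap_a\mathcal U_a=\bigcap_aK_a\supset K$. If $0\neq u\in\mathcal U$, then $\operatorname{lt}(u)$ satisfies (∗) for every $a$. So it lies in (3), and in particular has nonnegative degree. Subtract an element of $K$ with the same leading term, and induct on the degree. ∎

## 5. All cluster monomials are simple

Call a seed *good* if its variables are classes of real simple objects. By (R2), its cluster monomials are then classes of real simple objects. The initial seed is good by Lemma 3.

On the exponent lattice of a good seed, define the *height* $\operatorname{ht}(\gamma)=\{\gamma,\sum_j\varepsilon_j\}$, where the sum is over mutable indices. By (2), $\operatorname{ht}(b_k)=1$.

**Lemma 8.** *In a good seed, the Laurent expansion of a simple class $[L]$ has a unique monomial of largest height and a unique monomial of smallest height. Their coefficients are powers of $v$, and either monomial determines $L$.*

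*Proof.* The expansion exists by Proposition 7. Let $M$ be the product of the mutable objects. For $n\gg0$, $[M]^n[L]$ is a polynomial in the cluster. Its monomials are therefore the composition factors of $M^{*n}*L$.

By (R2), on these factors $\Lambda(M^{*n},-)=-\Lambda(-,M^{*n})$ is a fixed nonzero multiple of the height. By (R3), the two extremes are attained exactly at the head and the socle. These have multiplicity one and determine $L$. ∎

**Proposition 9.** *Every seed is good, and every exchange relation comes from a short exact sequence.*

*Proof.* Mutate a good seed at its variable $\xi$ with index $k$. The new variable $\xi'=E^\gamma+E^{\gamma+b_k}$ lies in $\mathcal U=K$. Write $\xi'=\sum c_L[L]$, where $0\ne c_L\in\Bbbk$ and the simple objects $L$ are distinct up to grading shift.

By Lemma 8, the top monomials of the $[L]$ are distinct. Those of greatest height therefore cannot cancel. The same holds at the bottom. It follows that:

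* all monomials of all the $[L]$ have height $\operatorname{ht}(\gamma)$ or $\operatorname{ht}(\gamma)+1$;
* exactly one object $L_+$ attains the larger height;
* exactly one object $L_-$ attains the smaller height, with bottom monomial $E^\gamma$.

If $L_+\ne L_-$, then $[L_-]\doteq E^\gamma$. This monomial has exponent $-1$ in $\xi$, and $\xi$ is not invertible in the mutated torus. So $E^\gamma\notin\mathcal U$, a contradiction. Hence only one $L$ occurs, and $\xi'\doteq[L]$.

The exchange relation has the form $\xi\xi'=m_1+m_2$, where the $m_i$ are monomials in the unchanged variables. They are real simple classes. So the convolution has length two, which gives the short exact sequence.

It remains to show that $L$ is real. Each $m_i$ quasi-commutes with $\xi'$, so $m_i\xi'$ is simple. Thus $\xi\xi'^2=m_1\xi'+m_2\xi'$ has length two. If $L*L$ were not simple, it would have a composition factor $N$ with $\xi[N]=m_1\xi'$ simple. By (R2), $[N]$ would quasi-commute with $\xi$. Then so would $m_1\xi'$, and hence $\xi'$. This contradicts $\{b_k,\varepsilon_k\}=1$. ∎

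## 6. The Q-system and its time evolution

In this section, clusters are considered up to multiplying their variables by frozen monomials.

**Proposition 10.** *For every real $s$, the classes $Q_{a,\lfloor t_as\rfloor}$ and $Q_{a,\lfloor t_as\rfloor+1}$ $(a\in I)$ form a cluster. The $Q_{a,m}$ satisfy (1), with frozen monomials as coefficients.*

*Proof.* The first assertion holds at $s=0$. Let $s$ increase. Whenever $t_as=k$ is an integer, mutate $Q_{a,k-1}$, treating simultaneous events in any order.

Inductively, the current cluster consists of pairs $Q_{c,n_c},Q_{c,n_c+1}$ with $n_c\le t_cs\le n_c+1$. Leading exponents identify its lattice isometrically with $\Gamma$. By (2), the column at $Q_{a,k-1}$ is $-(\alpha_a^\vee,k\alpha_a)$. Modulo $\Gamma_0$, this vector equals

$$-2(\omega_a^\vee,k\omega_a)+\sum_{c\sim a}\ \sum_{i=0}^{|C_{ac}|-1}\Big(\omega_c^\vee,\Big\lfloor\frac{t_ck+i}{t_a}\Big\rfloor\omega_c\Big).$$

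Each floor is $n_c$ or $n_c+1$, so the exchange relation is (1). Its second term has degree two less than its first. The new variable therefore has leading exponent $(\omega_a^\vee,(k+1)\omega_a)$ modulo $\Gamma_0$. It is simple by Proposition 9, so it is $Q_{a,k+1}$.

For decreasing $s$, mutate $Q_{a,k+1}$. Its column is the negative of the vector above, and the same argument applies. ∎

Now assume that $I$ is connected. The coroot lattice is a direct summand of $P^\vee$. So there is a symmetric integral form on $P^\vee$, viewed as a map $\kappa:P^\vee\to P$, with $\kappa(\alpha_a^\vee)=t_a\alpha_a$. Such a form is $W$-invariant. It satisfies $\kappa(P_0^\vee)\subset P_0$ and $\kappa(\omega_a^\vee)\equiv t_a\omega_a$ modulo $P_0$.

Define an automorphism $\sigma$ of $\mathcal D$ by

$$\sigma(x^\mu)=x^\mu,\qquad\sigma(t^\lambda)=v^{\langle\lambda,\kappa\lambda\rangle}x^{\kappa\lambda}t^\lambda.\tag{6}$$

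The factor multiplying $t^\lambda$ is the character at $t^\lambda$ of the level-one line bundle, suitably linearized on each component. So $\sigma$ acts on $\mathcal M$ and $K$ by tensoring with this bundle. It fixes $R$, permutes the simple classes, and preserves the frozen monomials. It acts on leading terms by $E^{\lambda,\mu}\mapsto E^{\lambda,\mu+\kappa\lambda}$. Hence $\sigma(Q_{a,m})$ is $Q_{a,m+t_a}$ times a frozen monomial.

**Lemma 11.** $\sigma(\mathcal A)=\mathcal A$.

*Proof.* By Proposition 10, $\sigma$ takes the initial cluster to a cluster. Suppose it takes some cluster to another. It then induces an isometry of their lattices, which matches the columns by (2).

So the image of a mutated variable has, up to a frozen monomial, the same two exponents as the corresponding mutated variable of the second cluster. Both are simple, so they agree up to a frozen monomial by Lemma 8. By induction, $\sigma$ takes every cluster to a cluster. The same holds for $\sigma^{-1}$. ∎

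## 7. The equality $\mathcal A=K$

Put $g_0=\prod_aX_a$, and $g_b=X_bY_b$ for $b\in I$.

**Proposition 12.** *Suppose $I$ is connected, and let $N\ge1$. The elements $\sigma^j(g_b)^N$, for $j\in\mathbb Z$ and $b\in I\cup\{0\}$, generate $K$ as a left ideal and as a right ideal.*

*Proof.* Let $J$ be the left ideal they generate. It is stable under $\sigma^{\pm1}$.

*Step 1: $J$ contains a power of every $X_b$.* Let $K^0\subset K$ be the commutative ring spanned by the $z^\lambda$ with $\lambda$ dominant. By Lemma 5, $J\cap K^0$ contains $g_0^N$ and

$$Z_b^Ng_b^N\doteq X_b^N\prod_{i=1}^N\big(X_b^2+q^{-i}z^{2\omega_b^\vee-\alpha_b^\vee}\big).$$

A prime of $K^0$ containing these elements contains some $X_a$. If $b\sim a$, then $X_a$ divides $z^{2\omega_b^\vee-\alpha_b^\vee}$, so the prime also contains $X_b$. By connectedness it contains every $X_b$. Hence there is an $n$ with $X_b^n\in J$ for all $b$.

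*Step 2: a vector fixed by all Demazure operators.* The $R_T$-submodule $\mathcal MJ\subset\mathcal M$ is stable under $\sigma^{\pm1}$ and all $D_i$. If $1\in\mathcal MJ$, applying $D$ gives $1\in J$. Suppose, then, that $1\notin\mathcal MJ$.

Let $\lambda$ be dominant with $\lambda_b>n$ for some $b$. Then $\lambda$ and $\lambda-n\omega_b^\vee$ have the same stabilizer. By Lemma 1, $O_{w\lambda}\in\mathcal MX_b^n\subset\mathcal MJ$ for all $w$. So the Schubert classes outside $\mathcal MJ$ have bounded dimension.

Choose $O_\nu\notin\mathcal MJ$ of maximal dimension. Put $n_i=0$ if $D_iO_\nu=O_\nu$, and $n_i=1$ otherwise. When $n_i=1$, maximality gives $D_iO_\nu\in\mathcal MJ$.

As operators on $\mathcal D$, $\sigma$ commutes with $s_i$ for $i\in I$. The definitions also give

$$s_0\sigma=x^{-\alpha_0}\sigma s_0,\qquad s_0x^\mu=x^{\langle\theta^\vee,\mu\rangle\alpha_0}x^\mu s_0.$$

Set $\mu=-\sum_{a\in I}n_a\omega_a$, $j=\langle\theta^\vee,\mu\rangle-n_0$, and $\tau=x^\mu\sigma^j$. Then $s_i\tau=x^{n_i\alpha_i}\tau s_i$ for all $i\in I\cup\{0\}$. Consequently

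$$D_i\tau=\begin{cases}\tau D_i,&n_i=0,\\ \tau+x^{\alpha_i}\tau D_i,&n_i=1.\end{cases}$$

So $m=\tau O_\nu$ satisfies $D_im\equiv m$ modulo $\mathcal MJ$ for every $i$. Also $m\notin\mathcal MJ$, because $\tau^{-1}$ preserves $\mathcal MJ$.

*Step 3: contradiction.* The element $u=Dm\in K$ is congruent to $m$. It is therefore also fixed by every $D_i$ modulo $\mathcal MJ$. For dominant $\lambda$ in the coroot lattice, right $K$-linearity gives

$$O_\lambda u=D_{i_1}\cdots D_{i_l}(u)\equiv u\pmod{\mathcal MJ}.$$

By Lemma 2, for $k\gg0$ the element $X_b^ku$ is a combination of classes that quasi-commute with $X_b$. Hence $X_b^{k+n}u\in KX_b^n\subset J$. So $O_\lambda u=\pm z^\lambda u\in J$ when $\lambda_b$ is large. This gives $u\in\mathcal MJ$, a contradiction.

Therefore $J=K$. Each $\sigma^j(g_b)$ is a cluster monomial times a frozen monomial. The bar involution of $K=\mathcal U$ thus gives the statement for right ideals. ∎

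**Theorem 13.** $\mathcal A=K$.

*Proof.* We induct on $|I|$. The case $I=\emptyset$ is trivial. The seed of a standard Levi subgroup is obtained from ours by freezing $X_b,Y_b$ at the omitted nodes.

**Disconnected case.** Suppose $I=I_1\sqcup I_2$, with both parts nonempty and no edges between them. Let $\Gamma^i$ be spanned by $\Gamma_0$ and the $e_a,f_a$ with $a\in I_i$.

The cluster algebra of the corresponding Levi subgroup is $\bigoplus_\gamma\mathcal A^iE^\gamma$. Here $\gamma$ runs over the span of the remaining $e_a,f_a$, and $\mathcal A^i\subset\mathcal A$ is supported in $\Gamma^i$. By induction, every term of (3) supported in $\Gamma^i$ is the leading term of an element of $\mathcal A^i$.

Since $W$ is a direct product, each $W_\lambda$-orbit sum times $z^\lambda$ is, up to a power of $v$, a product of two such terms. So $\operatorname{gr}\mathcal A=\operatorname{gr}K$, and $\mathcal A=K$.

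**Connected case.** We first observe that

$$g_b^Nu\in\mathcal A\quad\text{and}\quad ug_b^N\in\mathcal A\qquad(u\in K,\ b\in I\cup\{0\},\ N\gg0).\tag{7}$$

To see this, freeze the factors of $g_b$. The resulting cluster algebra equals its upper cluster algebra. For $b\in I$ this is the induction hypothesis. For $b=0$ it holds because the remaining principal part is zero, hence acyclic. So $u$ is a polynomial in the inverses of the factors of $g_b$ and in elements of $\mathcal A$ that quasi-commute with these factors. This proves (7).

To apply Proposition 12, we need $N$ to be independent of $u$. We get there in three steps.

*Step 1: $K=R\mathcal A$.* Each $\Bbbk[P]^{W_\lambda}$ is a finite $R$-module. Each dominant $\lambda$ is the sum of a dominant coweight and $\sum_{a:\lambda_a>0}\omega_a^\vee$, which has the same stabilizer as $\lambda$. So (3) gives finitely many $u_i$ with $K=\sum_iRu_iK^0$.

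Choose $N$ such that $u_ig_b^N\in\mathcal A$ for all $i$ and $b$. Since $g_b$ quasi-commutes with each $z^\lambda$, we get $Kg_b^N\subset R\mathcal A$. By Lemma 11, $K\sigma^j(g_b)^N\subset R\mathcal A$ for all $j$. Proposition 12 now gives $K=R\mathcal A$. In particular, $\mathcal M=R_T\mathcal A$.

*Step 2: $K$ is a finitely generated right $\mathcal A$-module.* Give $P\otimes\mathbb R$ the $W$-invariant positive semidefinite form with kernel $P_0\otimes\mathbb R$ and $(\mu,\kappa\alpha_b^\vee)=\mu_b$. For $f\in R_T$, let $|f|$ be the largest length of an exponent of $f$. The operator $D$ does not increase $|f|$. Let $\chi_\mu\in R$ be the irreducible character with highest weight $\mu$.

Fix $a$, and expand $X_a=\sum c_\lambda t^\lambda$ in $\mathcal D$. The point $t^{\omega_a^\vee}$ is a smooth point of the support, so $c_{\omega_a^\vee}^{-1}\in R_T$. Therefore $m_a=t^{-\omega_a^\vee}c_{\omega_a^\vee}^{-1}$ lies in $\mathcal M$, and

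$$m_aX_a=1+p_a,\qquad p_a=\sum_\beta c'_\beta\,t^{-\beta}\in\mathcal M.$$

Each $\beta$ here is the difference between $\omega_a^\vee$ and another weight of the corresponding representation of the dual group. So it is a sum of simple coroots in which $\alpha_a^\vee$ occurs. Let $\mathcal B_a$ be the finite set consisting of these $\beta$ and $\omega_a^\vee$.

For dominant $\mu$ and $k\ge1$, we have

$$x^{\mu+2\rho}=\big(x^{\mu+2\rho}\sigma^k(m_a)\big)\,\sigma^k(X_a)-x^{\mu+2\rho}\sigma^k(p_a).\tag{8}$$

Expand $x^{\mu+2\rho}\sigma^k(m_a)$ and $x^{\mu+2\rho}\sigma^k(p_a)$ in the Schubert basis. The $O_\nu$ that occur belong to a finite set independent of $\mu$ and $k$. By (6), each coefficient $f\in R_T$ is a sum, over $\beta\in\mathcal B_a$, of a fixed rational function times a power of $v$ times $x^{\mu-k\kappa\beta}$.

Clear the fixed denominators. Since Newton polytopes add under multiplication,

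$$|f|\le\max_{\beta\in\mathcal B_a}|\mu-k\kappa\beta|+\text{const}.$$

By Step 1, we can fix an expression in $R_T\mathcal A$ for each of these finitely many $O_\nu$. Also $\sigma^k(X_a)\in\mathcal A$.

Now apply the right $K$-linear map $D$ to (8). By the Weyl character formula, $D(x^{\mu+2\rho})$ is $\pm\chi_\mu$ times a frozen monomial. We obtain

$$\chi_\mu\in\sum_{\mu'}\chi_{\mu'}\mathcal A,\qquad|\mu'|\le\max_{\beta\in\mathcal B_a}|\mu-k\kappa\beta|+c,\tag{9}$$

with a constant $c$ independent of $\mu$, $k$ and $a$.

Given $\mu$, choose $a$ with $\mu_a$ maximal. Modulo central directions, every $\beta\in\mathcal B_a$ is a nonnegative rational combination of simple coroots, with positive coefficient at $a$. So there is a fixed $\epsilon>0$ with $(\mu,\kappa\beta)\ge2\epsilon|\mu|$ for all $\beta\in\mathcal B_a$.

Fix $k$ with $\epsilon k\ge c+1$. When $|\mu|$ is sufficiently large, $|\mu-k\kappa\beta|\le|\mu|-\epsilon k$. Then (9) involves only $\mu'$ with $|\mu'|\le|\mu|-1$.

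By induction, $K=R\mathcal A$ is generated as a right $\mathcal A$-module by the $\chi_\mu$ with $|\mu|$ bounded. Up to frozen monomials there are finitely many of these. So $K=\sum_ir_i\mathcal A$ for finitely many $r_i$.

*Step 3: conclusion.* By (7), choose $N$ with $g_b^Nr_i\in\mathcal A$ for all $b$ and $i$. Then $g_b^NK\subset\mathcal A$. By Lemma 11, $\sigma^j(g_b)^NK\subset\mathcal A$ for all $j$. By Proposition 12, these right ideals sum to $K$. Hence $K\subset\mathcal A$. ∎

Propositions 7, 9 and 10 and Theorem 13 prove Theorem A.

## 8. Removing the frozen variables, and integrability

Let $\mathfrak g$ be simple. Choose $G$ as above with derived group $G^{sc}$, for example $G=(G^{sc}\times T^{sc})/Z(G^{sc})$. Put $n=\det C$ and adjoin $v^{1/n}$.

### 8.1. The coefficient-free form

Let $\Gamma'=\Gamma_0^\perp$, the sum of the coroot and root lattices. Over $\mathbb Q$, decompose $\gamma=\bar\gamma+\gamma_0$ along $\Gamma'\oplus\Gamma_0$. The vectors $\bar\gamma$ form the sum of the coweight and weight lattices of $\mathfrak g$. Their quantum torus carries the coefficient-free seed with exchange matrix $B$ and commutation matrix $(B^T)^{-1}$. Let $\bar{\mathcal A}$ be its quantum cluster algebra. The mutations of Proposition 10 in $\bar{\mathcal A}$ form the quantum Q-system.

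The ring $K$ is graded by connected component and central character, that is, by $\Gamma/\Gamma'$. So a simple class is supported in one coset of $\Gamma'$, on which $\gamma_0=(\zeta,\chi)$ is constant. On homogeneous elements, the linear map $E^\gamma\mapsto E^{\bar\gamma}$, written $u\mapsto u^\circ$, satisfies

$$(uu')^\circ=v^{\{\gamma_0,\gamma_0'\}}\,u^\circ u'^\circ.\tag{10}$$

It takes quantum cluster variables to quantum cluster variables, so it maps $K=\mathcal A$ onto $\bar{\mathcal A}$. By their leading terms, the simple classes, taken modulo frozen monomials, map to a basis.

Let $\bar{\mathcal P}$ be the category of $G^{sc}[[t]]\rtimes\mathbb G_m$-equivariant perverse coherent sheaves on $\mathrm{Gr}_{G^{ad}}$. Its convolution uses the lifts $t^\lambda\in G^{sc}((t^{1/n}))$, so we take loop rotation through a further $n$-fold cover.

Each reduced component of $\mathrm{Gr}_G$ maps isomorphically to a component of $\mathrm{Gr}_{G^{ad}}$. Pushforward and restriction of equivariance give an exact functor $\Phi:\mathcal P\to\bar{\mathcal P}$, with the cohomological shift adjusted on each component. It identifies the simple objects of $\mathcal P$, modulo frozen objects and grading shifts, with those of $\bar{\mathcal P}$ modulo grading shifts.

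The two lifts of $t^\lambda$ differ by the central element $t^\zeta$. For homogeneous objects, this gives

$$[\Phi(F*F')]=q^{\langle\zeta,\chi'\rangle}[\Phi F][\Phi F'].$$

Comparing with (10), the map $[\Phi F]\mapsto v^{\langle\zeta,\chi+\rho\rangle}[F]^\circ$ is a ring isomorphism $K_0(\bar{\mathcal P})\to\bar{\mathcal A}$. We conclude:

**Corollary 14.** *For every simple $\mathfrak g$, the category $\bar{\mathcal P}$ is a monoidal categorification of the quantum cluster algebra with exchange matrix $B$.*

### 8.2. Proof of Theorem B

Put $H_a=(\chi_{\omega_a})^\circ$. These elements commute, by (10) and the commutativity of $R$. Their Laurent coefficients are nonnegative, because they are composition multiplicities, as in the proof of Lemma 8. Their leading terms are the fundamental characters, so they are algebraically independent, also at $v=1$.

The automorphism $\sigma$ fixes $\chi_{\omega_a}$. By its action on leading terms, it takes normalized monomials in the initial cluster to normalized monomials in the cluster $(Q_{b,t_b};Q_{b,t_b+1})$. So $H_a$ has the same expansion in these two clusters, which means that it is conserved. The first-order term of the commutator at $v=1$ gives Poisson commutativity. This proves part 1.

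For part 2, set $v$ and the frozen monomials equal to $1$ in the localization map of §2.3. The denominators $1-q^jx^\alpha$ remain nonzero. We obtain a ring map from $K$ to the Laurent polynomial ring in the $t^\lambda$ over $\mathbb C(T^{sc})$, where $\lambda$ now runs over the coweights of $\mathfrak g$.

Simple classes modulo frozen monomials have linearly independent images, by their leading terms. So this map factors through an embedding of the classical cluster algebra. Its image is $W$-invariant, and it sends $H_a$ to $\chi_{\omega_a}(x)$. By (6), time evolution becomes

$$x^\mu\mapsto x^\mu,\qquad t^\lambda\mapsto x^{\kappa\lambda}t^\lambda.$$

Write a nonzero rational conserved quantity as $f/g$, with $f,g$ coprime Laurent polynomials in $t$ over $\mathbb C(T^{sc})$. Time evolution multiplies each of $f,g$ by a unit. It preserves their supports, so this unit lies in $\mathbb C(T^{sc})$. The eigenvalues $x^{\kappa\lambda}$ are pairwise distinct. Hence $f$ and $g$ are monomials in $t$ with the same exponent.

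Thus $f/g\in\mathbb C(T^{sc})$. Being $W$-invariant, it is a rational function of the fundamental characters $H_a$. ∎
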